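\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}

\def\Z{\mathbb Z}\def\MM{\mathbb M}\def\one{\mathbf 1}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\sH{\mathsf H}\def\Lu{\mathrm R}\def\Nr{\mathrm N}\def\Ce{\mathrm C}
\def\wh{\widehat}\def\ti{\widetilde}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hc}{hc}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sh}{Sh}
\def\IC{\mathrm{IC}}\def\Hb{\Hom^\bullet}

\title[Jordan decomposition for non-connected groups]{On Jordan decomposition of characters for non-connected reductive groups}
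\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cabanes showed, under a hypothesis on $q$, that the characters of $\mathrm{SU}_n(q)$ have a Jordan decomposition commuting with twisted induction. We prove such a theorem for every reductive group, connected or not, and every Steinberg endomorphism. The unipotent characters of the centralizer then have to be projective, for an explicit cocycle. With an endoscopic group in place of the centralizer, a single bijection is compatible with each cohomology group of each parabolic Deligne--Lusztig variety, and with Shintani descent.
\end{abstract}

\maketitle

\section*{Introduction}

Jordan decomposition describes a Lusztig series of a finite reductive group through the unipotent characters of a centralizer in the dual group ([L84]). Many of its uses require that it commute with twisted induction. Bonnaf\'e obtained this for $\mathrm{SL}_n(q)$ ([B99], [B06]). Cabanes [C11] obtained it for $\mathrm{SU}_n(q)$, when $q$ satisfies a conjecture on Gelfand--Graev characters. In these theorems only the centralizer is allowed to be non-connected. Here the group $G$ itself is any reductive group. This takes in the extensions of finite reductive groups by diagonal, graph and field automorphisms.

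We prove the statement of Cabanes for all such $G$ and all $q$ (Theorem~\ref{Jordan}). A cocycle appears. It is trivial for connected $G$ and cannot be avoided in general. The proof goes through a non-connected endoscopic group $H$, for which we get more. There is one bijection for each Levi subgroup, independent of any parabolic subgroup, and these bijections commute with twisted induction in each cohomological degree (Theorem~\ref{Degreewise}). The bijection for $G$ also commutes with Shintani descent (Theorem~\ref{Shintani}). For the centralizer itself we reach the statement in each degree only for large $q$ (Remark~\ref{LargeQ}), and we make no claim on Shintani descent.

The closest earlier work is the following. Lusztig and Yun [LY20] identified the monodromic Hecke category of a connected group with that of its endoscopic group, and everything below rests on their results. For connected $G$ and a Frobenius endomorphism, Eteve [E25] proved that the resulting Jordan decomposition, with values in the endoscopic group, commutes with the derived Deligne--Lusztig functors. He also allows integral coefficients, which we do not. Solleveld [So25] gave an endoscopic Jordan decomposition for non-connected groups. To our knowledge its behavior under twisted induction and Shintani descent was not known.

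\section{Notations and background}

\subsection{Groups and cosets}\label{Cosets}
Algebraic groups are over $\overline{\mathbb F}_p$, and coefficients lie in $k=\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $K$ be a reductive group, possibly non-connected, with a Steinberg endomorphism $F$. Let $q>1$ be the real number such that some $F^n$ is a Frobenius endomorphism over $\mathbb F_{q^n}$.

We replace varieties by their perfections, which does not affect \'etale sheaves. Then $F$ is invertible, and we form $\wh K=K\rtimes\langle F\rangle$. The elements of $K_m=KF^m$ are said to have degree $m$. For $m\neq0$, the group $K$ has finitely many orbits on $K_m$, with finite stabilizers $K^\gamma$. We write $\Irr(K_m)$ for the disjoint union of the $\Irr(K^\gamma)$ over these orbits.

\subsection{Twisted induction}\label{TwistedInd}
As in [C11], a parabolic subgroup $P$ is a closed subgroup containing a Borel subgroup of $K^\circ$. It has Levi decompositions $P=U\rtimes L$ with $L=\Nr_P(L^\circ)$. If $\gamma\in K_m$ normalizes $L$ and $m\neq0$, put
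$$Y_P=\{g\in K\mid g^{-1}\gamma(g)\in\gamma(U)\}/(U\cap\gamma(U)),\qquad d=\dim Y_P,$$
$$\Lu^i_{L\subset P}=\mathrm H^{d+i}_c(Y_P)\otimes_{kL^\gamma}-.$$
Then $\sum_i(-1)^i\Lu^i_{L\subset P}$ is Lusztig's functor $\Lu^K_{L\subset P}$ multiplied by $(-1)^d=\epsilon_{K^\circ}\epsilon_{L^\circ}$. Replacing $\gamma$ by $\gamma^{-1}$ gives an isomorphic variety. Letting $\gamma$ vary in its coset $L_m$, we get maps $\Lu^i_{L\subset P}\colon\Z\Irr(L_m)\to\Z\Irr(K_m)$.

\subsection{Series}
Let $T\subset B$ be a maximal torus and a Borel subgroup of $K^\circ$. Put $b=\dim B$ and $\wh W=\Nr_{\wh K}(T)/T$. Let $\cL$ be a Kummer local system on $T$ whose stabilizer $\wh W_\cL$ has elements of degree $1$. The roots $\alpha$ with $(\alpha^\vee)^*\cL$ trivial form a root system $\Phi_\cL$, with Weyl group $W^\circ$ and length function $l^\circ$. We have $\wh W_\cL=W^\circ\rtimes\wh A$, where $\wh A$ is the stabilizer of the positive roots in $\Phi_\cL$.

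If $\gamma\in\Nr_{\wh K}(T)$ has degree $m\ne0$ and fixes $\cL$, then $\cL$ defines a character $\theta_\gamma$ of $T^\gamma$. The constituents of the various $\Lu_T^K(\theta_\gamma)$ form the series $\cE(K_m,\cL)\subset\Irr(K_m)$. Those obtained when $\gamma$ lies over a fixed coset of $W^\circ$ form a rational series. Individual cohomology groups give the same sets, and every character lies in exactly one series (apply [DL76] 6.2, 7.7 and [B06] \S11 to $K^\circ$).

\subsection{Hecke categories}
Let $\ti T\to T$ be the $n$-th power map, where $n$ is the order of $\cL$, and put $\ti B=B\times_T\ti T$. Consider the categories
$$\cH=\bigoplus_m\cH_m=\bigoplus_m D^b_c(\ti B\backslash K_m/\ti B),\qquad\cR=\bigoplus_m\cR_m=\bigoplus_m D^b_c(K_m/K).$$
For $m\neq0$ the category $\cR_m$ is semisimple. We identify its simple sheaves with $\Irr(K_m)$ by $\chi_V(g)=\tr(g^*,V_\gamma)$, where $g^*$ denotes the action of $g^{-1}$.

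We write direct images with compact support as integrals. For $X,Y\in\cH$ and $V\in\cR$ put
$$(X*Y)(\gamma)=\int_{x\in\wh K/\ti B}X(x)\otimes Y(x^{-1}\gamma),\qquad(V\star Y)(\gamma)=\int_{v\in\wh K}V(v)\otimes Y(v^{-1}\gamma).$$
Then $(\cH,*)$ is a rigid monoidal category, with unit $\one$. The dual $X^\vee$ is the Verdier dual, pulled back by inversion and shifted by $2b$. It comes with maps $\one\to X*X^\vee$ and $X^\vee*X\to\one$. We write ${}^\vee X$ for the dual on the other side.

The second formula makes $\cR$ monoidal and $\cH$ an $\cR$-module. Base change, together with the substitution $v\mapsto zvz^{-1}$, gives associative isomorphisms
\begin{equation}\label{Central}
(V\star X)*Y\cong V\star(X*Y),\qquad Z*(V\star Y)\cong{}^{F^n}V\star(Z*Y)\quad(Z\in\cH_n).
\end{equation}
Functors and natural transformations of $\cR$-modules will be called \emph{linear}.

Put $\hc V=V\star\one$, so that $\hc(V\star V')=\hc V*\hc V'$. Consider the maps
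$$K_m/K\xleftarrow{\ \pi\ }K_m/\ti B\xrightarrow{\ \rho\ }\ti B\backslash K_m/\ti B.$$
We have $\hc=\rho_!\pi^*$. Since $\pi$ is proper and $\rho$ is smooth, its right adjoint is $\ch=\pi_*\rho^!=\pi_!\rho^*[2b]$. By base change, $\ch$ is linear, and so are the unit and the counit.

\begin{lemm}\label{Linear}
Let $\Psi\colon\cH\to\cH$ be a linear functor and $\varphi\colon\ch\to\ch\Psi$ a linear natural transformation. There is $\nu\colon\one\to\Psi(\one)$ such that the map $\Hom(\hc V,Y)\to\Hom(\hc V,\Psi Y)$ induced by $\varphi$ is $f\mapsto\Psi(f)\circ(V\star\nu)$.
\end{lemm}

\begin{proof}
By naturality we may take $Y=\hc V$ and $f=\mathrm{id}$. Let $\nu$ be the image of $f$ when $V$ is the unit of $\cR$. Since $\varphi$ and the adjunction are linear, the general case follows on applying $V\star-$.
\end{proof}

Let $\cD$ be the summand of $\cH$ with left and right monodromy $\cL$. When we work inside $\cD$, the symbols $\one$ and $\hc$ refer to this summand. For $w\in\wh W_\cL$ we have the objects $\Delta_w,\IC_w,\nabla_w$ of $\cD$, perverse on $\wh K/B$. The sign of the monodromy is chosen so that $\Hb(V,\ch\nabla_w)$ computes the multiplicities of $\chi_V$ in the Deligne--Lusztig cohomology of $(T,\theta_{\dot w})$.

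Let $\cS=\bigoplus_m\cS_m$ consist of the direct sums of even shifts of the objects $\IC_{wa}[-l^\circ(w)]$, for $w\in W^\circ$ and $a\in\wh A$. Let $R$ be the symmetric algebra of $X(T)\otimes k$, with generators in degree $2$. Let $R_w$ be the bimodule attached to the graph of $w$.

A graded space on which a power of $F$ acts is \emph{pure} if its part of degree $j$ has weight $j$. The objects of $\cS$ and the $\nabla_w$ are given their usual Weil structures, normalized to weight $0$.

\begin{theo}[Lusztig--Yun, Soergel]\label{LY}\

{\rm(i)} $\cD$ is a direct sum of blocks indexed by $\wh A$. For $a\in\wh A$ the object $\xi_a:=\Delta_a=\IC_a=\nabla_a$ is invertible. Convolution with it permutes the $\IC_w$, and also the $\nabla_w$, as multiplication by $a$ does. In $\cH$ it is the product of a translation by an element of $\Nr_{\wh K}(T,B)$ and of objects $\Delta_s$, where $s$ is a simple reflection with non-trivial monodromy along its coroot.

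{\rm(ii)} $\cS$ is stable under $*$ and under duals. For $X,Y\in\cS$, the spaces $\Hb(X,Y)$ and $\Hb(X,Y*\nabla_w)$ are pure, and the first is even.

{\rm(iii)} Let $w_0$ be the longest element of $W^\circ$, and let $\Theta=\IC_{w_0}[-l^\circ(w_0)]$ be equipped with a non-zero map $\Theta\to\one$. This pair is unique up to unique isomorphism and has a unique coalgebra structure. Hence $\MM^\circ=\Hb(\Theta,-)$ is a lax monoidal functor from the neutral block to graded $R$-bimodules. It sends $\IC_w$ to the indecomposable Soergel bimodule of $w\in W^\circ$, and $\nabla_w$ to $R_w[l^\circ(w)]$.

{\rm(iv)} In the neutral block, the map $\MM^\circ X\otimes_R\MM^\circ Y\to\MM^\circ(X*Y)$ is bijective if $X$ or $Y$ lies in some $\cS*\nabla_w$. The functor $\MM^\circ$ is bijective on $\Hb(X,Y)$ for $X\in\cS$ and $Y\in\cS*\nabla_w$.

{\rm(v)} The algebra $\End^\bullet(\bigoplus_{w\in W^\circ}\IC_w)$ has finite global dimension.
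\end{theo}

\begin{proof}
Translating by $\Nr_{\wh K}(T,B)$ reduces us to sheaves on $K^\circ$, for which see [LY20] \S\S3--9. In particular [LY20] Theorem 9.2 reduces (iv) and (v) to the case of trivial $\cL$, where $\MM^\circ$ is equivariant cohomology.

There the first part of (iv) is the K\"unneth formula. For the second part, duality reduces us to $Y=\nabla_w$. It then says that the stalk of $X$ at $w$ is the largest torsion-free quotient of $\MM^\circ X$ supported on the graph of $w$, which follows from parity and localization.

The algebra in (v) is free over $R$. Its reduction modulo the augmentation ideal describes a regular block of category $\mathcal O$ ([S90]), so it has finite global dimension.
\end{proof}

Let $\Xi$ be the monoidal groupoid of the objects isomorphic to some $\xi_a$. Let $\cB$ be the crossed product of the category of graded $R$-bimodules by $\Xi$. Its objects are sums of symbols $N\cdot\xi$, and
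$$(N\cdot\xi_a)\otimes(N'\cdot\xi')=(N\otimes_R{}^aN')\cdot(\xi_a*\xi').$$
By the uniqueness in (iii), $\MM^\circ$ commutes coherently with conjugation by $\Xi$. So the formula $\MM(X*\xi)=\MM^\circ X\cdot\xi$ defines a lax monoidal functor $\MM\colon\cD\to\cB$, and it satisfies (iv) on all blocks.

\section{Endoscopic groups}

Let $(G,F,T,B,\cL)$ be as in \S1, and put $Z=\mathrm Z(G^\circ)$. Choose a non-degenerate rank one character sheaf $\psi$ on the unipotent radical $U^-$ of the opposite Borel subgroup. Let $\Pi$ be its stabilizer in $\Nr_{\wh G}(T,B)$. As $T/Z$ acts simply transitively on the possible $\psi$, the group $\Pi$ is an extension of $\wh G/G^\circ$ by $Z$. Put
$$\ti A=\wh A\times_{\wh G/G^\circ}\Pi ,$$
an extension of $\wh A$ by $Z$.

Let $H^\circ$ be the connected reductive group with maximal torus $T$ and root system $\Phi_\cL$. Give it the induced Borel subgroup $B_H$ and a sheaf $\psi_H$ as above. By the isogeny theorem, the action of $\wh A$ on $T$ extends uniquely to an action on $(H^\circ,B_H,\psi_H)$.

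\begin{defi}\label{Endoscopic}
Let $\wh H=(H^\circ\rtimes\ti A)/\{(z^{-1},z)\mid z\in Z\}$, and let $H$ be its part of degree $0$.
\end{defi}

This group is again of the kind described in \ref{Cosets}, and $\Nr_{\wh H}(T)/T=\wh W_\cL$. The sheaf $\cL$ extends to $H^\circ$, so $\theta_\gamma$ extends to a linear character of $H^{\circ\gamma}$. The series $\cE(H_m,\cL)$ consists of the characters lying over the product of $\theta_\gamma$ with a unipotent character.

\begin{prop}\label{SameXi}
The monoidal groupoids $\Xi$ of $\wh G$ and of $\wh H$ are equivalent, by an equivalence that is the identity on $\wh A$ and on scalars.
\end{prop}

\begin{proof}
For both groups we construct objects $\xi_x$ indexed by $x=(a,g)\in\ti A$, together with associative isomorphisms $\xi_x*\xi_y\cong\xi_{xy}$. They will have the following property.

\smallskip
$(\dagger)$ For $z\in Z$, the object $\xi_z$ is the translate of $\one$ by $z$. The isomorphism $\xi_x*\xi_z\cong\xi_{a(z)}*\xi_x$ comes from the fact that, on the support of $\xi_x$, right translation by $z$ equals left translation by $a(z)$.

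\smallskip
For $\wh H$, let $\xi_x$ be the translate of $\one$ by $x$.

For $\wh G$ we adapt the Whittaker rigidification of [LY20]. Consider the complexes on $\wh G/\ti B$ that have monodromy $\cL$ and are $(U^-,\psi)$-equivariant. They vanish off the open cells. So each component carries exactly one simple perverse object of this kind. Let $\mathcal W$ be the one on $G^\circ$. The others are its left translates $g\mathcal W$, with $g\in\Pi$.

The functor $-*\xi_a$ is an equivalence. It is t-exact by Artin's theorem, because $\Delta_a=\nabla_a$. Hence $\mathcal W*\xi_a\cong g\mathcal W$. Define $\xi_x$ to be $\xi_a$ together with such an isomorphism. Such pairs are unique up to unique isomorphism, and the product of two pairs is again a pair. This gives the associative isomorphisms. For $\xi_z$ we use the equality $\mathcal Wz=z\mathcal W$, and $(\dagger)$ follows.

Now let $t\in\ti T$ lie over $z\in Z$. Equivariance gives an isomorphism $\iota_t\colon\xi_z\to\one$, which is multiplicative in $t$. For $z=1$ it is the scalar prescribed by $\cL$. The connected group $\{(a(t),t)\mid t\in\ti T\}$ fixes $\dot a$, so it acts trivially on the stalk of $\xi_x$ there. With $(\dagger)$, this shows that conjugation by $\xi_x$ takes $\iota_t$ to $\iota_{a(t)}$.

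Every morphism between the $\xi_x$ is a multiple of some $\iota_t*\xi_x$. The rules just found therefore determine composition and product in $\Xi$, and they are the same for both groups.
\end{proof}

We fix such an equivalence. The functors $\MM$ of $\wh G$ and $\wh H$ now have the same target $\cB$. By Theorem~\ref{LY} they identify the two monoidal categories $\cS$.

\section{Parametrizing characters}

We return to an arbitrary $\wh K$, and fix $m\neq0$. For $Z\in\cS$ put $c_Z=Z*-*Z^\vee$. The next notion is modelled on Ocneanu's tube algebra.

\begin{defi}
A \emph{tube module} is a graded $k$-linear functor $h$ from $\cS_m$ to finite-dimensional graded spaces, together with maps $\tau_Z\colon h(X)\to h(c_ZX)$ for $Z\in\cS_0$. These maps are natural in $X$ and satisfy $\tau_\one=\mathrm{id}$, $\tau_{Z*Z'}=\tau_Z\tau_{Z'}$, and
$$h(f*X*Z^\vee)\,\tau_Z=h(Z'*X*f^\vee)\,\tau_{Z'}\qquad\text{for }f\in\Hb(Z,Z').$$
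\end{defi}

Let $X_0$ be an additive generator of $\cS_m$ up to shifts. Tube modules are then the finite-dimensional graded modules over an algebra $\cT$. It is spanned by symbols $[Z,f]$ with $f\in\Hb(c_ZX_0,X_0)$, modulo the last relation above. The symbol $[Z,f]$ acts on $h(X_0)$ as $h(f)\tau_Z$.

For $V\in\cR_m$ put
$$h_V=\Hb(\hc V[2b],-)=\Hb(V,\pi_!\rho^*-).$$
By \eqref{Central}, the map $\one\to Z*Z^\vee$ gives a map $\beta_Z\colon\hc V\to c_Z\hc V$. The formula $\tau_Z(f)=c_Z(f)\circ\beta_Z$ makes $h_V$ a tube module.

The following theorem is a variant of the descriptions of representations as a categorical center or trace ([L17], [E24], [GRV26]). We prove the form we need in the last section.

\begin{theo}\label{Tube}
The algebra $\cT$ is finite-dimensional and semisimple. The functor $V\mapsto h_V$ is an anti-equivalence between the objects of $\cR_m$ with constituents in $\cE(K_m,\cL)$ and the tube modules.
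\end{theo}

\begin{theo}\label{Bijection}
There is a bijection $\aleph\colon\cE(G_m,\cL)\to\cE(H_m,\cL)$ defined by $h_{\aleph V}\cong h_V$. It matches the rational series attached to the same coset of $W^\circ$.
\end{theo}

\begin{proof}
The two groups have the same tube modules. So a simple $V$ corresponds to a shift of a simple sheaf. Now $h_V(\IC_w)$ is a multiplicity space in the intersection cohomology of a projective variety. By the hard Lefschetz theorem its graded dimension is symmetric about $0$. This holds on both sides, so the shift is $0$. The rational series of $V$ is determined by the blocks on which $h_V$ is non-zero.
\end{proof}

We shall also have to compare objects lying outside $\cS$. A \emph{resolution} of $M\in\cD_m$ is a finite complex $P_\bullet\to M\to0$, with all $P_i$ in $\cS_m$, that becomes exact under $\Hb(X_0,-)$. It is the same thing as a finite projective resolution of the module $\Hb(X_0,M)$. By Theorem~\ref{LY}(v), one exists whenever this module is even. There is a dual notion $M\to I^\bullet$, and the next lemma has a dual form for contravariant functors.

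\begin{lemm}\label{Resolution}
Let $P_\bullet$ be a resolution of $M$, and let $\sH$ be a cohomological functor on $\cD_m$.

{\rm(i)} There is a spectral sequence with $E^1=\sH^\bullet(P_\bullet)$ converging to $\sH^\bullet(M)$. The part of degree $j$ of $E^2_i$ contributes to $\sH^{j-i}(M)$.

{\rm(ii)} Let $c$ be a triangulated functor preserving $\cS_m$. Let $\tau\colon\sH\to\sH c$ and $f\colon cM\to M$ be given. Then $f$ lifts to a chain map $f_\bullet\colon cP_\bullet\to P_\bullet$. For any such lift, $\sH(f_\bullet)\tau$ extends to an endomorphism of the spectral sequence with abutment $\sH(f)\tau$.

{\rm(iii)} Assume that $M$ and $\sH$ are equivariant under a power of $F$, and that $\Hb(X_0,M)$ and $\sH^\bullet(X_0)$ are pure. Then every $E^2_i$ is pure and $E^2=E^\infty$.
\end{lemm}

\begin{proof}
Put $M_0=M$ and build triangles $M_{i+1}\to P_i\to M_i\to$ inductively. The module of $M_{i+1}$ is the next syzygy, so $P_{i+1}\to P_i$ factors uniquely through $M_{i+1}$. The process ends, because $\cS_m$ generates $\cD_m$. These triangles give (i).

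In (ii), lifts exist by projectivity. Complete $(f_0,f)$ to a morphism of triangles. The resulting map $cM_1\to M_1$ is compatible with $f_1$, because $\Hom(cP_1,M_1)$ injects into $\Hom(cP_1,P_0)$. Continuing in this way gives a morphism of exact couples.

For (iii) we may take the resolution minimal, and apply (ii) to the Frobenius. The generators of each $P_i$ form a subquotient of a pure module, so $E^1$ is pure by induction on $i$. The differential $d^r$ changes the degree $j$ by $r-1$. It therefore vanishes for $r\geq2$.
\end{proof}

\section{Twisted induction}

Call a subgroup $\wh L=L\rtimes\langle\gamma\rangle$ of $\wh K$ \emph{relevant} if $L$ is a Levi subgroup containing $T$, and $\gamma\in\Nr_{\wh K}(T)$ has degree $1$ and fixes $\cL$. Let $P=U\rtimes L$ be a parabolic subgroup. Take $B=B_LU$, and consider
$$j\colon\ti B_L\backslash\wh L/\ti B_L\longrightarrow\ti B\backslash\wh K/\ti B .$$
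In degree $0$, the functor $j_*$ identifies $\cH^L_0$ with the complexes supported on $P$. Since $P/\ti B=L/\ti B_L$, the functor $j^*$ commutes with left and right convolution by $\cH_0^L$. By rigidity, so does $j_*$. For $w$ of degree $1$ we have $j_*\nabla^L_w=\nabla_w[-d]$.

For $V\in\cR_1$ define ${}^*\Lu V\in\cR^L_1$ by
$${}^*\Lu V(\gamma)=\int_{u\in U}V(\gamma u)\,[2\dim U].$$
If $V$ is a sheaf, pulling back along $g\mapsto g^{-1}\gamma g$ shows that the $i$-th cohomology of ${}^*\Lu V[-d]$ at $\gamma$ is $(V_\gamma\otimes\mathrm H_c^{d+i}(Y_P))^{K^\gamma}$. On characters this is the adjoint of $\Lu^i_{L\subset P}$.

Integrating over $\ti B=\ti B_LU$ in two steps gives $j^*\hc V[2b]\cong\hc({}^*\Lu V)[2\dim B_L]$. This isomorphism commutes with conjugation of the variable by $L$, hence with $\beta_Z$ for $Z\in\cS_0^L$. So we have an isomorphism of tube modules
\begin{equation}\label{Restriction}
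h_{{}^*\Lu V}(Y)\cong\Hb(\hc V[2b],j_*Y)\qquad(Y\in\cS_1^L).
\end{equation}

As $P$ varies we need all the Borel subgroups containing $T$. For two of them, define $\cD(B_1,B_2)$ from $\ti B_1\backslash\wh K/\ti B_2$. Let $\nabla_{12}$ be the $*$-extension of the rank one local system on $B_1B_2$.

Let $B_0$ be the Borel subgroup used in \S2. Let $u_i\in W^\circ$ take the positive system of $\Phi_\cL$ defined by $B_0$ to the one defined by $B_i$. The simple perverse sheaf $\eta_i$ of $B_0\dot u_i^{-1}B_i$ is minimal in its block. So it is clean and invertible, as in Theorem~\ref{LY}(i) ([LY20] \S5). We extend $\MM$ to $\cD(B_1,B_2)$ by
$$\MM(X)=R_{u_1}\otimes\MM(\eta_1*X*\eta_2^{-1})\otimes R_{u_2^{-1}}.$$
This extension is still lax monoidal, and $\MM(\nabla_{12})$ is a shift of $R$.

Now let $\wh L\subset\wh G$ be relevant. Let $\wh H_L\subset\wh H$ be the subgroup containing $T$ whose roots are those of $L$ lying in $\Phi_\cL$, and whose Weyl group is $\wh W^L_\cL$. The roots of $U$ lying in $\Phi_\cL$ define a parabolic subgroup $P_H$ with Levi subgroup $H_L$. Let $d_H=\dim Y_{P_H}$.

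For $\wh L$, define $\MM_L=\MM j_*$ in degree $0$ and $\MM_L=\MM j_*[d-d_H]$ in degree $1$. For $\wh H_L$ use $\MM j_*$ in both degrees. In degree $0$ these functors are monoidal, and in degree $1$ they commute with the two actions of $\cS^L_0$.

They send the minimal object $\xi^L_a$ to the same invertible object $R_w\cdot\xi_{a'}$, where $a=wa'$ in $W^\circ\rtimes\wh A$. Since $\cS_1^L=\cS_0^L*\xi_a^L$, they are fully faithful on $\cS_0^L$ and $\cS_1^L$, with the same images for $\wh L$ and $\wh H_L$. For the same reason they keep the second property of Theorem~\ref{LY}(iv). As in Theorem~\ref{Bijection}, we get a bijection
$$\aleph_L\colon\cE(L_1,\cL)\longrightarrow\cE((H_L)_1,\cL).$$

\begin{lemm}\label{Independence}
The bijection $\aleph_L$ depends neither on $B_L$ nor on $P$.
\end{lemm}

\begin{proof}
Two choices of $B_L$ are related by conjugation with a minimal object $\eta$ of $L$. By \eqref{Central} this conjugation transports the modules $h_V$. The image of $\eta$ in $\cB$ is the same bimodule $R_u$ for $L$ and for $H_L$. This settles $B_L$.

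For $P$, it is enough to show that $\MM_L$ is independent of $P$ up to isomorphism, for any $\wh K$. Let $P'$ be a second choice. Let $j$, $j'$ and $j''$ be the maps attached to the pairs $(P,P)$, $(P',P')$ and $(P,P')$.

Restricting the convolution integral from $K/\ti B$ to the closed substack $L/\ti B_L$ makes the pull-back functors oplax monoidal. So their right adjoints are lax monoidal. With $N=j''_*\one$, we get maps
$$j_*Y*N\longrightarrow j''_*Y\longleftarrow N*j'_*Y .$$
They are compatible with the two actions of $\cS_0^L$, and they are isomorphisms in degree $0$.

In degree $1$, write $Y$ as the translate of an object of $\cH_0^L$ by an element normalizing $(T,B_L)$. We see that each of the two maps is obtained from a map $\nabla_{12}*\nabla_{23}\to\nabla_{13}$ by convolving on the left. Here the $B_i$ are products of $B_L$ with unipotent radicals normalized by $L$.

We claim that $\MM$ sends $\nabla_{12}*\nabla_{23}\to\nabla_{13}$ to a non-zero multiple of
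$$r=\prod\{\alpha\notin\Phi_\cL\mid\alpha\text{ is positive for }B_2\text{ and negative for }B_1\text{ and }B_3\}.$$
This makes sense for any three Borel subgroups containing $T$. The map is an isomorphism when lengths add. By associativity, a minimal gallery from $B_2$ to $B_3$ reduces the claim to the case where $B_1=B_3$ is adjacent to $B_2$ along a root $\alpha$.

If $\alpha\in\Phi_\cL$, then $\MM$ is equivariant cohomology on the rank one group, and the map preserves the class $1$. If $\alpha\notin\Phi_\cL$, the sheaves are clean. The map is then the restriction from the compactly supported equivariant cohomology of an affine line to the origin, which is multiplication by $\pm\alpha$. This proves the claim.

In our situation the set of roots defining $r$ is stable under the part of degree $0$ of $\wh W^L_\cL$. So $r$ acts in the same way on both sides of each object of $\MM(\cS^L_0)$. All the bimodules involved are torsion-free. Dividing each of our two maps by its own factor $r$ therefore gives isomorphisms that still commute with the two actions of $\cS_0^L$.
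\end{proof}

\begin{theo}\label{Degreewise}
Let $\wh L\subset\wh M$ be relevant subgroups of $\wh G$. Let $P$ be any parabolic subgroup of $M$ with Levi subgroup $L$. Then for every $i\in\Z$,
$$\aleph_M\circ\Lu^i_{L\subset P}=\Lu^i_{H_L\subset P_H}\circ\aleph_L\qquad\text{on }\Z\cE(L_1,\cL).$$
\end{theo}

\begin{proof}
Let $j$, $d$ and $d_H$ refer to $L\subset M$. Choose a parabolic subgroup $U'\rtimes M$ of $G$ to define $\MM_M$. By Lemma~\ref{Independence} we may use $U'\rtimes P$ to define $\MM_L$. Then $\MM_L=\MM_M\,j_*[d-d_H]$ in degree $1$.

Let $Y$ generate $\cS_1^L$, and put $N=j_*Y[d-d_H]$. On $\cS_1^M$ we have
$$\Hb(-,N)=\Hb(\MM_M-,\MM_LY).$$
So $N$ and its counterpart for $H$ have the same resolution $P_\bullet$. Let $[Z,f]$ be an element of degree $0$ in the tube algebra of $L$. It induces a map $c_ZN\to N$, whose lifts $f_\bullet$ can also be chosen the same on both sides.

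By Deligne's theorem, $\ch$ takes pure values on $\cS$. By Lemma~\ref{Resolution}(iii) the spectral sequence for $\ch N$ degenerates. Since $\cR_1$ is semisimple, so does the one for $\Hb(\hc V[2b],N)$.

By Lemma~\ref{Resolution}(ii), the trace of $[Z,f]$ on each graded piece of the latter space is then determined by the complex $h_V(P_\bullet)$ and its endomorphism $h_V(f_\bullet)\tau_Z$. These are the same for $V$ and $\aleph_MV$. Such traces determine a graded module over a semisimple algebra. So \eqref{Restriction} shows that ${}^*\Lu V[-d]$ and ${}^*\Lu(\aleph_MV)[-d_H]$ have the same tube module.

Finally, if $V$ is outside the series, then $\hc V=0$ in $\cD$, and so $h_{{}^*\Lu V}=0$. Taking adjoints gives the theorem.
\end{proof}

We now pass from $H$ to the centralizer. Say that $\wh K$ and $\wh K^*$ are \emph{dual} if their root data are dual and their groups $\wh W$ are identified, compatibly with the actions on the root data. Such an identification reverses degrees, because the dual endomorphism $F^*$ is a transpose. This is why the passage is not formal: it changes $q$ into $q^{-1}$. We handle it by deformation. Generic algebras of this kind, and the use of Tits' theorem for them, appear in [E26].

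\begin{prop}\label{Duality}
Let $\wh K$ and $\wh K^*$ be dual. There are bijections $\cE(L_1,1)\to\cE(L^*_{-1},1)$, for all relevant $\wh L\subset\wh K$, which commute with $\sum_i(-1)^i\Lu^i_{L\subset P}$. They respect rational series. They also respect the scalar by which a central element acts, for central elements of $\wh K$ and $\wh K^*$ of degree $0$ with the same image in $\wh W$.
\end{prop}

\begin{proof}
For trivial $\cL$, the constant sheaves give canonical objects $\xi_a$. The functor $\MM_L$ is the equivariant cohomology functor of $\wh L$.

An element $w$ acts on $X(T)\otimes k$ as $q^{-\deg w}\bar w$, where the $\bar w$ form a finite group. Identify $X(T^*)\otimes k$ with this space by an invariant form. There $w$ acts as $q^{\deg w}\bar w$.

Form $\cB$ over $k[t^{\pm1}]$, letting $w$ act as $t^{\deg w}\bar w$. We get tube algebras $\cT_L(t)$ in degree $1$. At $t=q$ this is the algebra of $L^*_{-1}$. At $t=q^{-m}$ it is the algebra of $L_m$, whenever $m>0$ is congruent to $1$ modulo a suitable integer. Call these values of $t$ \emph{geometric}.

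By Step 2 of \S\ref{ProofTube}, $\cT_L(t)$ is the $0$-th homology of a finite complex of free $k[t^{\pm1}]$-modules, of finite rank in each degree. At geometric values this complex has no higher homology. So $\cT_L(t)$ is free over the local rings at these values, and its fibers there are semisimple.

Choose a finite extension of $k(t)$ that splits all these algebras. In it choose one valuation ring over each geometric value, and let $\Lambda$ be their intersection. This is a Dedekind domain over which the algebras are separable. Choose graded lattices in the simple generic modules. By Tits' deformation theorem they specialize bijectively to the simple modules at each geometric value. Comparing $t=q^{-1}$ with $t=q$ defines our bijections. As in Theorem~\ref{Bijection}, no shift occurs, and rational series are respected. A central element $z$ acts through $\tau_{\xi_z}$, a central element of finite order in $\cT_L(t)$. So its eigenvalue is constant.

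Let $h$ and $h'$ be such lattices for $K$ and for $L$, specializing to characters $\chi_t$ and $\chi'_t$. Write the central idempotent of $h'$ as a $\Lambda$-linear combination of symbols $[Z,f]$. Take a resolution $P_\bullet$ and lifts over $\Lambda$, as in the proof of Theorem~\ref{Degreewise}. Let $\sigma\in\Lambda$ be the alternating sum of the traces of the lifted combination on $h(P_\bullet)$.

By \eqref{Restriction} and Lemma~\ref{Resolution}(ii), the value of $\sigma$ at a geometric point is
$$\pm\operatorname{rank}(h')\sum_i(-1)^i\langle\chi_t,\Lu^i_{L\subset P}\chi'_t\rangle,$$
with a sign independent of $t$. This integer is bounded by the rank of $h(P_\bullet)$. So $\sigma$ takes some value infinitely often, and is therefore constant.
\end{proof}

Let $\wh G^*=G^{\circ*}\rtimes(\wh G/G^\circ)$, for the pinned action on the dual of $G^\circ$, with degrees reversed. It is dual to $\wh G$, and we write it as $G^*\rtimes\langle F^*\rangle$. Levi and parabolic subgroups of $G$ and $G^*$ correspond through their roots and Weyl groups.

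Let $s\in(G^{\circ*})^{F^*}$ be semisimple. Denote by $\cE(G^F,[s])$ the set of irreducible characters lying over the rational series $\cE(G^{\circ F},[s])$. Take $T$ to be $F$-stable and dual to a torus containing $s$, and let $\cL$ correspond to $s$. Write $F$ also for a lift to $\Nr_{\wh H}(T)$ of the image of $F$ in $\wh W_\cL$. Let $\theta$ be the linear character of $H^{\circ F}$ defined by $\cL$.

Then $E=H^F/\ker\theta$ is a central extension, by the group $\mu=\theta(H^{\circ F})\subset k^\times$, of
$$A^F:=H^F/H^{\circ F}\cong\Ce_{G^*}(s)^{F^*}/\Ce^\circ_{G^*}(s)^{F^*}.$$
For a Levi subgroup $L^*$ containing $s$, let $\cE(\Ce_{L^*}(s)^{F^*},1)_E$ be the set of unipotent characters of $\Ce_{L^*}(s)^{F^*}\times_{A^F}E$ on which $\mu$ acts tautologically. These are the projective unipotent characters for the cocycle of $E$.

\begin{theo}\label{Jordan}
Let $G$ be any reductive group, $F$ any Steinberg endomorphism, and $s$ as above. For all dual pairs $L,L^*$ of rational Levi subgroups with $s\in L^{*\circ}$, including $G,G^*$, there are bijections
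$$\aleph_{L,s}\colon\cE(L^F,[s])\longrightarrow\cE(\Ce_{L^*}(s)^{F^*},1)_E$$
such that, for every parabolic subgroup $P$ with Levi subgroup $L$,
$$\aleph_{G,s}\circ\epsilon_{G^\circ}\epsilon_{L^\circ}\Lu^G_{L\subset P}=\epsilon_{\Ce^\circ_{G^*}(s)}\epsilon_{\Ce^\circ_{L^*}(s)}\Lu^{\Ce_{G^*}(s)}_{\Ce_{L^*}(s)\subset\Ce_{P^*}(s)}\circ\aleph_{L,s}.$$
If $\Pi\to\wh G/G^\circ$ splits, the index $E$ can be dropped. This is so when $G$ is connected, and when $\mathrm Z(G^\circ)=1$.
\end{theo}

\begin{proof}
Put $C=\Ce_{G^*}(s)$. After conjugating by an element of $C^\circ$, we may assume that $L^*$ contains $T^*$. This replaces $F^*$ by another element over the same coset of $W^\circ$. Dually, $\wh L$ is relevant. By Theorems~\ref{Bijection} and~\ref{Degreewise} we may then replace $G$ and $L$ by $H$ and $H_L$.

Consider
$$K=H^\circ H^F\times_{A^F}E,\qquad K^*=C^\circ C^{F^*}\times_{A^F}E,$$
with trivial action of $F$ and $F^*$ on $E$. The groups $\wh K$ and $\wh K^*$ are dual. Discarding the components that are not rational has changed neither the finite groups nor the varieties.

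The group $K^F$ has the linear character $\lambda(h,e)=e\bar h^{-1}\in\mu$, where $\bar h$ is the image of $h$ in $E$. It equals $\theta^{-1}$ on $H^{\circ F}$ and is tautological on $\mu$. So inflation followed by multiplication by $\lambda$ takes our characters of $H^F$ bijectively to the unipotent characters of $K^F$ that are tautological on $\mu$. The same holds for Levi subgroups.

This operation commutes with each $\Lu^i$. Indeed, the Lang covering of the affine space $F(U)$ gives, through $\lambda$, a $\mu$-torsor. This torsor is trivial, since $|\mu|$ is prime to $p$. Its section through $1$ defines a locally constant function $f$ on $Y_P$ with $f(gyl)=\lambda(g)f(y)\lambda(l)$. Multiplication by $f$ is the required isomorphism.

It remains to apply Proposition~\ref{Duality} and to replace $\gamma$ by $\gamma^{-1}$, as allowed in \ref{TwistedInd}.

If $\Pi\to\wh G/G^\circ$ splits, then $\wh H=H^\circ\rtimes\wh A$. By Lang's theorem we may take $F\in\wh A$. Then $\theta$ extends to $H^F=H^{\circ F}\rtimes A^F$, so the cocycle is trivial. For connected $G$ the quotient $\wh G/G^\circ$ is $\Z$, so a splitting exists.
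\end{proof}

\begin{rema}
For $G=\mathrm{SL}_n$ this is the theorem of [C11], without any hypothesis on $q$.

In general $E$ cannot be dropped. Take $G=\{g\in\mathrm{GL}_2\mid\det g=\pm1\}$ with $q\equiv3\pmod4$. Let $s$ have order $2$ in a split torus of $\mathrm{PGL}_2$. The two characters of $\mathrm{SL}_2(q)$ of degree $(q+1)/2$ are conjugate under $G^F$, so $\cE(G^F,[s])$ has one element. On the other hand $A^F$ is a Klein four-group, and $\Ce_{G^*}(s)^{F^*}$ has four unipotent characters.
\end{rema}

\begin{rema}\label{LargeQ}
The generic complexes $h(P_\bullet)$ in Proposition~\ref{Duality} depend only on $\wh W$ and on the action $w\mapsto\bar w$. Their homology commutes with specialization outside a finite set of values of $t$. So Theorem~\ref{Jordan} holds for each $\Lu^i$ separately when $q$ is large in terms of these data for $K$. We do not know whether it does for every $q$.
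\end{rema}

\section{Shintani descent}

A \emph{Weil object} of $\cR_m$ is an object $V$ together with an isomorphism ${}^FV\cong V$. The centralizer of $\gamma$ in $\wh K$ then acts on $V_\gamma$. We put $\chi_V(\gamma,\delta)=\tr(\delta^*,V_\gamma)$. Let $\lambda_V$ be the automorphism of $V$ that acts on each $V_\gamma$ as $\gamma^*$. It is a scalar if $V$ is simple.

An \emph{extension} $\ti\chi$ of an $F$-stable character $\chi\in\Irr(K_m)$, for $m\geq1$, is a Weil structure with $\lambda_V=1$. Its Shintani descent is the family of class functions on the groups $K^\delta$, for $\delta\in K_1$, given by
$$(\Sh\ti\chi)(\delta,g)=\chi_V(g^{-1}\delta^m,\delta)$$
(see [D16]). For $m=1$ the extension is unique. In that case $\Sh$ is the twisting operator, which is unitary.

For connected $G$ and $m=1$, Digne and Michel [DM21] conjectured the analogue of the next theorem with $\Ce_{G^*}(s)$ in place of $H$.

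\begin{theo}\label{Shintani}
Let $m\geq1$. A character $\chi\in\cE(G_m,\cL)$ is $F$-stable if and only if $\aleph\chi$ is. For each extension $\ti\chi$, the function $\Sh\ti\chi$ lies in the span of $\cE(G_1,\cL)$, and $\aleph\chi$ has an extension $\ti\chi'$ such that
$$\aleph(\Sh\ti\chi)=\Sh\ti\chi'.$$
\end{theo}

For a Weil object $V$, formula \eqref{Central} defines $\beta_Z$ and $\tau_Z$ for $Z$ of any degree. Fix $\xi\in\Xi$ of degree $1$. Again by \eqref{Central}, $h_{{}^FV}\circ c_\xi\cong h_V$ as tube modules. So by Theorem~\ref{Tube}, a Weil structure on $V$ amounts to an isomorphism of tube modules $\tau_\xi\colon h_V\to h_V\circ c_\xi$. Hence $\aleph$ lifts to Weil objects and preserves all the operators $\tau_Z$.

\begin{lemm}\label{Twist}
There are maps $e_X\colon X*X^\vee\to\one$, depending only on the monoidal category $\cS$, and an integer $c$, depending only on $K$, with the following property. For every Weil object $V$ of $\cR_m$ and every $X\in\cS_m$, the operator
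$$u_X:=h_V(X*e_X)\circ\tau_X$$
on $h_V(X)$ is $q^{cm}$ times the operator induced by $\lambda_V$.
\end{lemm}

\begin{proof}
Let $Z\in\cH_n$ and $Y\in\cH$. Consider the complex
$$\gamma\longmapsto\int_{g\in K_n/\ti B}\int_{g'\in K/\ti B}Y(g^{-1}\gamma g')\otimes Z(g'^{-1}g)\,[2b].$$
It equals both ${}^{F^n}\ch(Y*Z)$ and $\ch(Z*Y)$. This identification is compatible with the action of $\cR$ on $Y$. It gives isomorphisms
$$t_Z\colon\Hb(\hc V,Y*Z)\to\Hb(\hc V,Z*Y),$$
which are natural and multiplicative in $Z$. For $Y=\one$ the integral is over $g=\gamma g'$, so $t_Z$ is induced by $\lambda_V$.

When $V$ is the unit of $\cR$, the map $t_Z$ comes by Yoneda's lemma from a natural isomorphism $Z^\vee\cong{}^\vee Z$. This gives maps $e'_Z\colon Z*Z^\vee\to\one$. Apply Lemma~\ref{Linear} to the functor $Z*-*{}^\vee Z$, conjugated by $F^{-n}$. We get, for every $V$,
$$t_Z=h_V(Z*Y*e'_Z)\circ\tau_Z.$$

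The indecomposable objects of a block of $\cS$ have only scalar endomorphisms of degree $0$. Each has a non-zero graded map to the object $\xi_a$ of its block. So a natural isomorphism $Z^\vee\cong{}^\vee Z$ on $\cS$ is determined by its values on the $\xi_a$.

For invertible $Z$, let $\kappa(Z)$ be the scalar $\one\to Z*Z^\vee\xrightarrow{e'_Z}\one$. It suffices to show that $\kappa(\xi_a)=q^{-c\deg a}$ for some integer $c$. We then let $e$ be the family normalized by $\kappa=1$.

For an isomorphism $f\colon\one\to Z^{-1}*Z$ we have $t_Z(f)*Z=\kappa(Z)\,Z*f$. So $\kappa$ is multiplicative, and we can use the factorization in Theorem~\ref{LY}(i).

For the translation by $g\in\Nr_{\wh K}(T,B)$, both $t$ and $\tau$ are given by transport of structure. The first uses $\rho^*$ and the second uses $\rho^!$. They differ by the degree of $g$ on $B$, which is $q^{\pm b\deg g}$.

It remains to prove that $\kappa(\Delta_s)=1$. The sign rule gives $\kappa(\one[1])=-1$. So we must show that $\kappa(Z)=-1$ for the sheaf $Z=\Delta_s[-1]$.

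This is a computation on $\mathbb P^1$. As kernels on pairs of non-zero vectors in the plane, $Z$ and a shift $Y$ of its inverse are
$$Z(x,y)=\mathcal K(\det(x,y)),\qquad Y(y,z)=\mathcal K^{-1}(\det(z,y)),$$
where $\mathcal K$ is a non-trivial Kummer sheaf. There are isomorphisms $f\colon Y*Z\to\one[-2]$ and $f'\colon Z*Y\to\one[-2]$. Both are given by restricting to the diagonal and integrating the constant sheaf over an affine line. Both therefore come from the fundamental class of the variety of pairs of distinct points. So their Verdier duals correspond under $t$.

We compare $f'*Z$ and $Z*f$ on the stalk of $Z*Y*Z$ at $((1,0),(0,1))$. Write the two intermediate vectors as $(u,1)$ and $(1,v)$. The stalk is
$$\mathrm H^2_c\big(\{uv\neq1\},\mathcal K^{-1}(1-uv)\big),$$
and the two maps are integration over $\{v=0\}$ and over $\{u=0\}$. Their sum is the pairing with the class of the divisor $uv=0$. This class is pulled back by $uv$ from the second cohomology of the affine curve $\mathbb A^1\setminus\{1\}$, so it vanishes. Hence $f'*Z=-Z*f$, and $\kappa(Z)=-1$.
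\end{proof}

\begin{proof}[Proof of Theorem~\ref{Shintani}]
Let $V$ and $V'$ be simple Weil sheaves on $K_m$ and $K_n$, with $m,n\geq1$. Put
$$S(V,V')=\sum_{(\gamma,\delta)}|K^\gamma\cap K^\delta|^{-1}\chi_V(\gamma,\delta)\,\chi_{V'}(\delta,\gamma),$$
the sum being over the $K$-orbits of commuting pairs in $K_m\times K_n$. If $n=1$ and $\lambda_V=\lambda_{V'}=1$, this is $\langle\Sh\ti\chi,\chi_{V'}\rangle$.

We express $S$ through convolution, in the spirit of [D16]. For $\varepsilon\in K_{m+n}$, conjugation by $\varepsilon$ is an endomorphism of $K_m$, some power of which is a Frobenius. The Lefschetz formula gives
\begin{equation}\label{Lefschetz}
\lambda_V\lambda_{V'}S(V,V')=\sum_{\varepsilon\in K_{m+n}/K}|K^\varepsilon|^{-1}\tr\big(\varepsilon^*,(V\star V')_\varepsilon\big).
\end{equation}
Here and below, traces on graded spaces are alternating.

The formula is indeed valid for a root $\phi$ of a Frobenius, with $\phi^r$ a Frobenius say. Embed the variety in the $r$-th power of a compactification by $x\mapsto(x,\phi x,\dots,\phi^{r-1}x)$. Then $\phi$ extends to the closure, with nilpotent differential at its fixed points. By [V20], local terms are the naive ones at fixed points where the differential has no non-zero fixed vector.

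Suppose that $V$ and $V'$ lie in different series. Then $\hc V*\hc V'=0$ for every monodromy. So $V\star V'=0$ and $S(V,V')=0$. Thus $\Sh$ respects series. From now on both lie in the series of $\cL$.

Let $\nu$ be the number of positive roots of $K$, and let $W_\cL$ be the part of degree $0$ of $\wh W_\cL$. Let $V''$ be a simple sheaf of the series, supported on the orbit of $\varepsilon$. Sum [DL76] 7.1 and 7.5 over the components of $K_{m+n}$. This gives
$$\frac{\dim V''_\varepsilon}{|K^\varepsilon|}=\frac{q^{-(m+n)\nu}}{|W_\cL|}\sum_{w\in\wh W_\cL,\ \deg w=m+n}\frac{\tr\big(1,h_{V''}(\nabla_w)\big)}{|T^w|}.$$
Resolve the $\nabla_w$ and apply Lemma~\ref{Twist} to $V\star V'$. The right side of \eqref{Lefschetz} becomes a fixed power of $q^{m+n}$ times a linear combination of the numbers
$$\tr\big(u_X,\Hb(\hc V*\hc V',X)\big),\qquad X\in\cS_{m+n}.$$
The coefficients are the same for $G$ and for $H$.

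We claim that these numbers are also the same. The module $h_V$ lies in degrees of one parity, so after a shift we may choose a resolution $\hc V\to I^\bullet$. Apply the dual form of Lemma~\ref{Resolution}(ii) to the functor $\sH=\Hom(-*\hc V',X)$ and the map $\beta_X\colon\hc V\to c_X\hc V$.

The resolution and the lifts $I^i\to c_XI^i$ can be chosen from the knowledge of $h_V$ and $\tau_X$ alone. Up to an even shift, $\sH^\bullet(I^i)$ is the finite-dimensional space $h_{V'}({}^\vee I^i*X)$. The induced operator on it is $\tau_X$, followed by a morphism of $\cS$ built from the lift, from evaluation maps and from $e_X$. This proves the claim.

By Lemma~\ref{Twist}, $\lambda_{\aleph V}/\lambda_V$ is a fixed power of $q^m$. Multiply the Weil structures of all the $\aleph V$ by one power of $q$, so that $\lambda_{\aleph V}=\lambda_V$. We have then shown that
$$S(\aleph V,\aleph V')=q^{c'(m+n)}S(V,V')$$
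for a constant $c'$. For $m=n=1$ and $\lambda_V=\lambda_{V'}=1$, both matrices are unitary. So $c'=0$, and the case $n=1$ is the theorem.
\end{proof}

\section{Proof of Theorem~\ref{Tube}}\label{ProofTube}

The algebra $\cT$ acts on $\Hb(V,\ch X_0)$, naturally in $V$. So we have a homomorphism
$$\cT\longrightarrow\End^\bullet(\ch X_0).$$
The category $\cR_m$ is semisimple, and the constituents of $\ch X_0$ are exactly the elements of $\cE(K_m,\cL)$. It is therefore enough to prove that this homomorphism is bijective.

Put $\mathfrak Z=\ti B\backslash K/\ti B$. A complex $J$ on $\mathfrak Z\times\mathfrak Z$ defines a linear functor $\Omega_J$ on $\cH$ by
$$\Omega_JY(\gamma)=\int_{x\in K/\ti B}\int_{y\in\ti B\backslash K}J(x,y)\otimes Y(x^{-1}\gamma y^{-1}).$$
We have $\Omega_{Z\boxtimes Z'}Y=Z*Y*Z'$. Let $i\colon\mathfrak Z\to\mathfrak Z\times\mathfrak Z$ be the map $x\mapsto(x,x^{-1})$, and put $D=i_!k[2b](b)$.

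\medskip
\noindent{\bf Step 1.} {\sl We have $\Omega_D\cong\hc\ch$ as linear functors. Moreover $\Hb(D,Z\boxtimes Z')\cong\Hb(Z^\vee,Z')$, naturally in $Z$ and $Z'$.}

\medskip
By base change, both functors send $Y$ to
$$\gamma\longmapsto\int_{x\in K/\ti B}\int_{z\in\ti B}Y(x^{-1}\gamma zx)\,[2b].$$
Both linear structures come from the substitution $v\mapsto x^{-1}vx$. The second assertion follows from the adjunction $(i_!,i^!)$ and from the description of $Z^\vee$ by Verdier duality.

\medskip
\noindent{\bf Step 2.} {\sl The space $\cT$ is the $0$-th homology of a finite complex with no higher homology, and it has the same graded dimension as $\End^\bullet(\ch X_0)$.}

\medskip
By Step 1,
$$\End^\bullet(\ch X_0)=\Hb(\Omega_DX_0,X_0).$$
Only the summand of $D$ with all four monodromies equal to $\cL$ contributes, and we replace $D$ by this summand.

Theorem~\ref{LY} applies to $K\times K$. So $D$ has a resolution $D\to I^\bullet$ by sums of objects $Z\boxtimes Z'$ with $Z,Z'\in\cS_0$. By Step 1 it corresponds to a projective resolution of the bimodule $(Z,Z')\mapsto\Hb(Z^\vee,Z')$.

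Consider the complex $\Hb(\Omega_{I^\bullet}X_0,X_0)$. Its $0$-th homology is the tensor product of that bimodule with $(Z,Z')\mapsto\Hb(Z*X_0*Z',X_0)$. By definition, this tensor product is $\cT$.

Both bimodules are pure. By Lemma~\ref{Resolution}(iii) the spectral sequence degenerates. A class of degree $j$ in $E^2_i$ thus gives a class of degree $j-i$ and weight $j$ in $\End^\bullet(\ch X_0)$. The latter space is pure, because $\rho$ is smooth and $\pi$ is proper. So $E^2_i=0$ for $i>0$, and the edge map $E^2_0\to\End^\bullet(\ch X_0)$ is bijective.

\medskip
\noindent{\bf Step 3.} {\sl The homomorphism $\cT\to\End^\bullet(\ch X_0)$ is onto.}

\medskip
By Step 2, the space $\Hb(\hc\ch X_0,X_0)$ is spanned by composites
$$\hc\ch X_0\xrightarrow{\ \Omega_\varphi\ }Z*X_0*Z'\xrightarrow{\ f\ }X_0,\qquad\varphi\colon D\to Z\boxtimes Z'.$$
Put $\Psi=Z*-*Z'$. The adjoint of $\Omega_\varphi$ is a linear natural transformation $\ch\to\ch\Psi$. By Lemma~\ref{Linear} it comes from a map $\nu\colon\one\to Z*Z'$.

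This map is the composite of $\one\to Z*Z^\vee$ with $Z*g$, for some $g\colon Z^\vee\to Z'$. So our composite is the image of the symbol $[Z,f\circ(Z*X_0*g)]$. Together with Step 2, this proves the theorem.\qed

\section*{References}
\parindent=0pt\parskip=3pt

[B99] C. Bonnaf\'e, Produits en couronne de groupes lin\'eaires, {\sl J. Algebra} {\bf 211} (1999), 57--98.

[B06] C. Bonnaf\'e, Sur les caract\`eres des groupes r\'eductifs finis \`a centre non connexe : applications aux groupes sp\'eciaux lin\'eaires et unitaires, {\sl Ast\'erisque} {\bf 306}, 2006.

[C11] M. Cabanes, On Jordan decomposition of characters for $\mathrm{SU}(n,q)$, arXiv preprint, December 2011.

[DL76] P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, {\sl Ann. of Math.} {\bf 103} (1976), 103--161.

[D16] T. Deshpande, Shintani descent for algebraic groups and almost characters of unipotent groups, {\sl Compositio Math.} {\bf 152} (2016); arXiv:1504.06198.

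[DM21] F. Digne and J. Michel, Commutation of Shintani descent and Jordan decomposition, {\sl Indag. Math.} {\bf 32} (2021); arXiv:2007.08819.

[E24] A. Eteve, Free monodromic Hecke categories and their categorical traces, arXiv:2412.13323.

[E25] A. Eteve, Jordan decomposition, categorical traces and Deligne--Lusztig theory, arXiv:2501.04113.

[E26] A. Eteve, Generic unipotent representations of finite reductive groups, arXiv:2611.16014.

[GRV26] D. Gaitsgory, N. Rozenblyum and Y. Varshavsky, Applications of (higher) categorical trace II: Deligne--Lusztig theory, arXiv:2603.26957.

[L84] G. Lusztig, {\it Characters of reductive groups over a finite field}, Ann. of Math. Studies {\bf 107}, Princeton, 1984.

[L17] G. Lusztig, Non-unipotent representations and categorical centres, {\sl Bull. Inst. Math. Acad. Sinica} {\bf 12} (2017).

[LY20] G. Lusztig and Z. Yun, Endoscopy for Hecke categories, character sheaves and representations, {\sl Forum Math. Pi} {\bf 8} (2020), e12; revised version, arXiv:1904.01176.

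[S90] W. Soergel, Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe, {\sl J. Amer. Math. Soc.} {\bf 3} (1990), 421--445.

[So25] M. Solleveld, Endoscopy for representations of disconnected reductive groups over finite fields, arXiv:2507.16304.

[V20] Y. Varshavsky, Local terms for transversal intersections, arXiv:2003.06815.

\end{document}
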